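\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Gram}{\mathrm{Gram}}
\newcommand{\bth}{{\boldsymbol\theta}}
\newcommand{\sixj}[1]{\bigg|\begin{matrix}#1_1&#1_2&#1_3\\#1_4&#1_5&#1_6\end{matrix}\bigg|}

\begin{document}
\title{\bf Relative Turaev-Viro invariants, angle structures and the Volume Conjecture for triangulations of large valence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Yang's Volume Conjecture for the relative Turaev-Viro invariants whenever the cone angle at each edge is at most a universal constant times the valence of that edge. The constant depends neither on the manifold nor on the triangulation. If all valences exceed a universal bound, the conjecture therefore holds for all cone angles in $[0,2\pi]$. This proves the Chen-Yang Volume Conjecture for the corresponding hyperbolic $3$-manifolds with totally geodesic boundary, and for all their finite covers. The proof rewrites the invariant as an integral over circle-valued angle structures.
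\end{abstract}

\section{Introduction}

Let $\mathcal T$ be an ideal triangulation of a compact $3$-manifold $M$ with non-empty boundary. We write $T$ for its set of tetrahedra and $E$ for its set of edges. A \emph{corner} is a pair consisting of a tetrahedron and one of its six edges. The \emph{valence} $d_e$ of $e\in E$ is the number of corners at $e$. Throughout, $r\geqslant3$ is odd, $q=e^{2\pi\ii/r}$ and $[n]=(q^n-q^{-n})/(q-q^{-1})$. For $\mathbf b\in\{0,\dots,r-2\}^E$, Yang \cite{Y} defined the \emph{relative Turaev-Viro invariant}
$$\TV_r(M,E,\mathbf b)=\sum_{\mathbf a}\prod_{e\in E}\mathrm H(a_e,b_e)\prod_{s\in T}\bigg|\begin{matrix}a_{s_1}&a_{s_2}&a_{s_3}\\a_{s_4}&a_{s_5}&a_{s_6}\end{matrix}\bigg|,\qquad \mathrm H(a,b)=(-1)^{a+b}[(a+1)(b+1)].$$
Here $\mathbf a$ ranges over the $r$-admissible colorings of the edges, and $s_1,\dots,s_6$ are the edges of $s$. (See Section \ref{sixj}.) The choice $\mathbf b=\mathbf 0$ gives the Turaev-Viro invariant $\TV_r(M)$.

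A \emph{hyperbolic polyhedral metric} on $(M,\mathcal T)$ realizes the tetrahedra as truncated hyperideal tetrahedra and the face pairings as isometries. It is determined by its cone angles $\bth=(\theta_e)$ at the edges \cite[Theorem 1.2 (b)]{LY}, and we denote it by $M_{E_\bth}$. As in \cite{Y}, we allow $\theta_e=0$, in which case $e$ has length $0$ and degenerates to a cusp. If every $\theta_e$ is $2\pi$, the metric is hyperbolic with totally geodesic boundary.

\begin{conjecture}[{\cite[Conjecture 1.3]{Y}}]\label{VC}
Let $\mathbf b^{(r)}$ be colorings with $\big|2\pi-4\pi b^{(r)}_e/r\big|\to\theta_e$ for each $e\in E$, and suppose that $M_{E_\bth}$ exists. Then
$$\lim_{r\to\infty}\frac{2\pi}{r}\log\big|\TV_r(M,E,\mathbf b^{(r)})\big|=\Vol(M_{E_\bth}).$$
\end{conjecture}

The case $\mathbf b^{(r)}=\mathbf 0$ is the Chen-Yang Volume Conjecture \cite{CY} for manifolds with totally geodesic boundary.

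Yang \cite[Theorem 1.4]{Y} proved Conjecture \ref{VC} for $\bth$ in a neighborhood of $\mathbf 0$ that depends on $\mathcal T$. Wong and Yang \cite{WY2} found the leading coefficient in that range. Three recent papers reach the cone angle $2\pi$.
\begin{itemize}
\item Shen \cite{S} proved the Chen-Yang conjecture for sufficiently long integral fillings of a fixed fundamental shadow link complement.
\item Meng, Wu, Yang and Yang \cite{MWYY} treated integral fillings, with cone singularities, whose volume is within $\delta$ of that of the complement, where $\delta$ depends on the complement. Under doubling, this corresponds to the condition $\Vol(M_{E_\bth})>|T|v_8-\delta(\mathcal T)$, where $v_8$ is the volume of the regular ideal octahedron.
\item Meng, Wu and Yang \cite{MWY} proved the Chen-Yang conjecture for the orientable manifolds with a one-edge triangulation. To our knowledge these are the only manifolds with totally geodesic boundary for which it was known.
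\end{itemize}

Our main result has a hypothesis that is checked one edge at a time and is uniform over all triangulations.

\begin{theorem}\label{main}
There is a universal constant $c>0$ with the following property. Let $(M,\mathcal T)$ be any ideally triangulated compact $3$-manifold with non-empty boundary, and let $\bth\in[0,2\pi]^E$ satisfy
$$\theta_e\leqslant c\,d_e\quad\text{for every }e\in E.$$
Then $M_{E_\bth}$ exists and Conjecture \ref{VC} is true for $(M,\mathcal T,\bth)$.
\end{theorem}

Taking $N\geqslant2\pi/c$ removes all restrictions on the cone angles.

\begin{theorem}\label{CY}
There is a universal integer $N$ such that, if every edge of $\mathcal T$ has valence at least $N$, then Conjecture \ref{VC} is true for all $\bth\in[0,2\pi]^E$. In particular, $M$ is hyperbolic with totally geodesic boundary, and
$$\lim_{r\to\infty}\frac{2\pi}{r}\log|\TV_r(M)|=\Vol(M).$$
The same holds for every finite cover of $M$.
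\end{theorem}

For example, Theorem \ref{CY} applies to all finite covers of the one-edge manifolds with at least $N/6$ tetrahedra. The deficit $|T|v_8-\Vol(M)$ is multiplied by the degree of the cover. It is therefore unbounded in the range of Theorem \ref{CY}, whereas the arguments of \cite{Y,MWYY} need it to be small. If $M$ is oriented, the doubling formula \cite[Theorem 1.2]{Y} turns both theorems into statements about the growth of the relative Reshetikhin-Turaev invariants of the double of $M$.

We deduce both theorems from an asymptotic formula. Let $l_e$ be the length of $e$ in $M_{E_\bth}$. For $s\in T$, let $\Gram_s$ be the $4\times4$ matrix with diagonal entries $1$ whose $(i,j)$ entry is $-\cosh$ of the length of the edge joining the $i$-th and $j$-th vertices of $s$. Put
$$\mathbb T(\bth)=2^{3|T|-|E|}\det\Big(\frac{\partial\theta_e}{\partial l_{e'}}\Big)\prod_{s\in T}\sqrt{-\det\Gram_s}.$$
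These are the determinants by which Wong and Yang \cite{WY3} compute the adjoint twisted Reidemeister torsion. We will see that $\mathbb T>0$ in our range. Let $\epsilon_r=(-1)^{(r+1)/2}$, let $\chi=|E|-|T|$ be the Euler characteristic of $M$, and let $\beta_2=\operatorname{rank}\mathrm H_2(M;\mathbb Z_2)$.

\begin{theorem}\label{asymp}
Let $\bth$ be as in Theorem \ref{main} and $\mathbf b^{(r)}$ as in Conjecture \ref{VC}. Put
$$\theta^{(r)}_e=\Big|2\pi-\frac{4\pi(b_e^{(r)}+1)}r\Big|,\qquad k_e=\min\{b_e^{(r)}+1,\ r-1-b_e^{(r)}\},$$
and let $l_e^{(r)}$ be the edge lengths for the cone angles $\bth^{(r)}$. Then
$$\TV_r(M,E,\mathbf b^{(r)})=\frac{\epsilon_r^{\chi}\,2^{\beta_2}}{\sqrt{\mathbb T(\bth^{(r)})}}\Big(\frac{r^{3/2}}{4\pi}\Big)^{\chi}\prod_{e:\,\theta_e=2\pi}\Big(1-e^{-2k_el_e^{(r)}}\Big)\,e^{\frac r{2\pi}\Vol(M_{E_{\bth^{(r)}}})}\Big(1+O\Big(\frac1r\Big)\Big).$$
\end{theorem}

Dihedral angles are less than $\pi$, so $M_{E_\bth}$ can exist only if $\theta_e<\pi d_e$ for all $e$. The linear dependence on the valence in Theorem \ref{main} is thus of the right order, and the full conjecture corresponds to $c=\pi$. We do not prove the full conjecture, and we do not compute $c$ or $N$. In particular, the cases of \cite{MWY} with few tetrahedra are not recovered here.

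\medskip
\noindent\textbf{Outline of the proof.} Ohtsuki's method \cite{O} applies Poisson summation and the saddle point approximation to the whole state sum. We apply them only to a single tetrahedron, which is why our constants are universal.

In Proposition \ref{computation} we write the invariant exactly as an integral, over circle-valued angle structures, of a product of Fourier transforms of quantum $6j$-symbols. In Proposition \ref{FT} we show that this Fourier transform is asymptotically positive at small angles, with growth rate the volume of the tetrahedron with those dihedral angles, and is uniformly smaller elsewhere. This needs a reflection symmetry of the $6j$-symbol. That such symmetries cancel the large Fourier terms was discovered in \cite{S,MWYY,MWY}. We obtain the version we need, an exact holomorphic interpolation, in a different way, from Barrett's duality \cite{Ba} (Proposition \ref{interp}).

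In Section \ref{Asy} we maximize the volume over angle structures, with the edge lengths as Lagrange multipliers. This is the variational principle of Casson and Rivin \cite{Ri} in the form given by Luo and Yang \cite{LY}. It is also used in \cite{LMSWY} for the $\mathrm U_q\mathfrak{sl}(2;\mathbb R)$ invariants.

\section{Preliminaries}

We put $h=2\pi/r$ and use the coordinate $x=h(a+1)-\pi$ for a color $a$. The colors $0,\dots,r-2$ then form the set
$$X=h\big(\mathbb Z+\tfrac12\big)\cap(-\pi,\pi).$$
Let $X_0\subset X$ correspond to the even colors. The reflection $x\mapsto-x$ is $a\mapsto r-2-a$, so $X$ is the disjoint union of $X_0$ and $-X_0$. The \emph{face triples} of indices are $(1,2,3)$, $(1,5,6)$, $(2,4,6)$ and $(3,4,5)$. For $x\in\mathbb C^6$ we put $x^*=(x_4,x_5,x_6,x_1,x_2,x_3)$. A function of several variables is called \emph{even} if it is even in each variable separately.

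\subsection{Quantum factorials}

Let $f(n)=\prod_{k=1}^n2\sin(kh)=(2\sin h)^n[n]!$. Since $f(r-1)=-\epsilon_rr$ and $\sin((r-k)h)=-\sin(kh)$,
\begin{equation}\label{compl}
(-1)^kf(k+1)f(r-2-k)=\epsilon_rr\qquad(0\leqslant k\leqslant r-2).
\end{equation}
Let $\Lambda(u)=-\int_0^u\log|2\sin t|\,dt$ be the Lobachevsky function, continued holomorphically from $(0,\pi)$ to the strip $0<\operatorname{Re}u<\pi$. Then $v_8=8\Lambda(\pi/4)=3.6638\ldots$ We use two known estimates.

\begin{lemma}\label{fact}
\begin{enumerate}[(1)]
\item \cite[Proposition 4.1]{DK} Uniformly for $0\leqslant n<r$, $\log|f(n)|=-\Lambda(nh)/h+O(\log r)$.
\item \cite[Section 3.3]{Y}, \cite[Section 2.3]{WY1} There are constants $C_h>0$ and holomorphic functions $\Lambda_h$ on the strip, real on $(0,\pi)$, such that $\Lambda_h=\Lambda+O(h^2)$ uniformly on compact sets and
$$f(n)=C_h\,e^{-\Lambda_h(h(n+1/2))/h}\qquad(0\leqslant n\leqslant(r-3)/2).$$
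\end{enumerate}
\end{lemma}

Up to an additive constant, $2\ii\,\Lambda_h(u)=\varphi_r(u)-u(u-\pi)$, where $\varphi_r$ is the quantum dilogarithm of \cite{Y}.

\subsection{Quantum $6j$-symbols}\label{sixj}

A triple of colors is \emph{$r$-admissible} if it satisfies the triangle inequalities and its sum is even and at most $2(r-2)$. A $6$-tuple, or a coloring of $\mathcal T$, is $r$-admissible if the triple on each face is. Let $T_1,\dots,T_4$ be the half-sums of $a_1,\dots,a_6$ over the face triples. Let $Q_1,Q_2,Q_3$ be the half-sums over $(1,2,4,5)$, $(1,3,4,6)$, $(2,3,5,6)$, and put $Q_4=r-2$. The quantum $6j$-symbol is
$$\sixj a=\ii^{\,-\sum a_i}\prod_{\text{faces}}\Delta\ \sum_{k=\max T_i}^{\min Q_j}\frac{(-1)^k[k+1]!}{\prod_{i=1}^4[k-T_i]!\prod_{j=1}^3[Q_j-k]!}.$$
On a face with colors $a,b,c$ and half-sum $S$, the factor $\Delta$ is the principal square root of $[S-a]![S-b]![S-c]!/[S+1]!$. The terms with $k>Q_4$ in the definition of \cite{Y} vanish.

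For such a face put $\Theta=f(S-a)f(S-b)f(S-c)f(r-2-S)$. The sixteen arguments occurring on the four faces are the numbers $Q_j-T_i$. Define
\begin{equation}\label{F}
F(x)=\frac{2\sin h}{r}\prod_{\text{faces}}\sqrt\Theta\ \sum_{k=\max T_i}^{\min Q_j}\frac1{\prod_{i=1}^4f(k-T_i)\prod_{j=1}^4f(Q_j-k)}
\end{equation}
for admissible $x\in X^6$, and $F(x)=0$ for the other $x\in X^6$.

\begin{lemma}\label{sym}
\begin{enumerate}[(1)]
\item The quantum $6j$-symbol is $\epsilon_rF(x)$ times a product of four signs, one for each face, each depending only on $r$ and the colors of that face.
\item $F$ is unchanged if the signs of the three $x_i$ at a vertex of the tetrahedron are changed.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (\ref{compl}), $\Delta=\pm\ii^{\,S}\sqrt{2\epsilon_r\sin h/r}\,\sqrt\Theta$. As $\sum T_i=\sum a_i$, the four factors $\ii^{\,S}$ cancel $\ii^{\,-\sum a_i}$. By (\ref{compl}) again, the $k$-th summand of the $6j$-symbol is $\epsilon_rr/(2\sin h)$ times the $k$-th summand in (\ref{F}).

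(2) (Compare \cite[Lemma A.3]{DKY}.) By symmetry we may change the signs of $x_4,x_5,x_6$. We have
$$h\big(Q_j-T_i+\tfrac12\big)=\frac\pi2-\frac14\sum_{n=1}^3\Big(\sigma_n(x_n-x_{n+3})+\sigma'_n(x_n+x_{n+3})\Big),$$
where $\sigma$ and $\sigma'$ run over the four sign vectors with product $1$ as $i$ and $j$ vary. So the change transposes the matrix $(Q_j-T_i)$, up to the order of rows and columns. Admissibility says that the entries are non-negative integers, and the sum in (\ref{F}) runs over all ways of writing them as $\alpha_i+\alpha'_j$ with non-negative integers $\alpha_i,\alpha'_j$. Both are preserved. On each face either no sign or two signs change, and this permutes the four arguments in $\Theta$.
\end{proof}

Let $\mathsf F$ be the even function on $X^6$ that agrees with $F$ on $X_0^6$.

Let $x$ and $y$ be the coordinates of the colors $a$ and $b$. Then $h(a+1)(b+1)=xy/h+\pi(a+b+2)-\pi r/2$, so
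\begin{equation}\label{H}
\mathrm H(a,b)=\frac{\epsilon_r}{\sin h}\cos\frac{xy}h.
\end{equation}

\begin{theorem}[Barrett \cite{Ba}; see {\cite[Section 4]{Be}} for this root of unity]\label{Barrett}
For an $r$-admissible $6$-tuple $(b_1,\dots,b_6)$ of even colors,
$$\sum_{\mathbf a}\prod_{i=1}^6\mathrm H(a_i,b_i)\sixj a^2=\Big(\frac r{4\sin^2h}\Big)^3\bigg|\begin{matrix}b_4&b_5&b_6\\b_1&b_2&b_3\end{matrix}\bigg|^2,$$
where $\mathbf a$ runs over the $r$-admissible $6$-tuples of even colors. The same identity holds for any even $\mathbf b$ if the symbol of a non-admissible tuple is taken to be $0$.
\end{theorem}

The exponents $2$ denote ordinary squares. By (\ref{H}) and Lemma \ref{sym} (1), the entire even function
\begin{equation}\label{G}
G_h(z)=\Big(\frac4r\Big)^3\sum_{x\in X_0^6}F(x)^2\prod_{i=1}^6\cos\frac{x_iz_i^*}h
\end{equation}
satisfies $G_h=\mathsf F^2$ on $X_0^6$, and hence on all of $X^6$.

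\subsection{The volume of truncated hyperideal tetrahedra}

For $x\in\mathbb R^6$, let $\tau_1,\dots,\tau_4$ and $\eta_1,\eta_2,\eta_3$ be the half-sums of the $x_i$ corresponding to $T_i$ and $Q_j$, and let $\eta_4=0$. For $t\in\mathbb R$ put
$$u_i=\frac\pi4+t-\tau_i,\qquad w_j=\frac\pi4-t+\eta_j.$$
The map $(x,t)\mapsto(u,w)$ is an affine isomorphism onto the hyperplane $\sum u_i+\sum w_j=2\pi$. On the simplex $\Omega=\{u_i\geqslant0,\ w_j\geqslant0\}$ define
$$\Phi(x,t)=\sum_{i=1}^4\Lambda(u_i)+\sum_{j=1}^4\Lambda(w_j)-\frac12\sum_{i,j=1}^4\Lambda(u_i+w_j).$$
This function is holomorphic near the origin. Since $\Lambda''(\pi/4)=-1$ and $\Lambda''(\pi/2)=0$,
\begin{equation}\label{Taylor}
\Phi(x,t)=v_8-\frac14\sum x_i^2-4\Big(t-\frac14\sum x_i\Big)^2+O(|(x,t)|^3).
\end{equation}

\begin{theorem}[\cite{MY,U,C}; see {\cite[Section 5.3]{Y}}]\label{vol}
Suppose $|x_i|+|x_j|+|x_k|<\pi$ for each face triple. Then $\max_t\Phi(x,t)$ is the volume of the truncated hyperideal tetrahedron with dihedral angles $|x_1|,\dots,|x_6|$, labelled so that each face triple consists of three edges meeting at a vertex.
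\end{theorem}

For $x\in\mathbb C^6$ near $0$, let $V(x)$ be the critical value of $\Phi(x,\cdot)$ near $t=0$. By Theorem \ref{vol} and the identity theorem, the holomorphic function $V$ is even. Put
\begin{equation}\label{W}
W(p)=V(2p^*)=v_8-\sum p_i^2+O(|p|^4).
\end{equation}
For small real $p$, this is the volume of the tetrahedron with dihedral angles $2|p_i|$ in which each face triple bounds a face. By the Schl\"afli formula, $-\partial W/\partial p_i$ is the length of its $i$-th edge when $p_i\geqslant0$.

The inequality in the next lemma is due to \cite{BDKY}, and the strict form is used in \cite{Y,MWYY}. We include a proof because we rely on the strictness.

\begin{lemma}\label{max}
On $\Omega$ we have $\Phi\leqslant v_8$, with equality only at the origin.
\end{lemma}

\begin{proof}
Write $s_{ij}=u_i+w_j$. Suppose first that all $s_{ij}\leqslant\pi$, which means that $|x_i|+|x_j|+|x_k|\leqslant\pi$ on each face triple. By the Schl\"afli formula, the volume in Theorem \ref{vol} strictly decreases along rays from $x=0$. So by continuity $\Phi(x,t)<v_8$ if $x\neq0$. The function $\Phi(0,t)$ is strictly concave, with its maximum $v_8$ at $t=0$.

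Now suppose some $s_{ij}>\pi$. Divide the sixteen pairs $(i,j)$ into four perfect matchings. Then $\Phi$ is the average over the matchings of
$$\Psi=\sum_{(i,j)\text{ in the matching}}\big(\Lambda(u_i)+\Lambda(w_j)-2\Lambda(s_{ij})\big),$$
and in each matching the four $s_{ij}$ add up to $2\pi$. For $u,w\geqslant0$ with $s=u+w\leqslant\pi$, the expression $\Lambda(u)+\Lambda(w)-\Lambda(s)$ is the volume of an ideal tetrahedron, and for fixed $s$ it is largest when $u=w$. Hence
\begin{equation}\label{ideal}
0\leqslant\Lambda(u)+\Lambda(w)-\Lambda(s)\leqslant2\Lambda(s/2)-\Lambda(s)=2\Lambda\big((\pi-s)/2\big)\leqslant s\log2.
\end{equation}

Consider a matching with a pair $(u,w)$ of sum $s>\pi$. The numbers $s-\pi$ and the other three $s_{ij}$ are non-negative with sum $\pi$. So $\sum\Lambda(s_{ij})\geqslant\Lambda(\pi)=0$, by the first inequality in (\ref{ideal}). Moreover $\Lambda(u)+\Lambda(w)-\Lambda(s)\leqslant(s-\pi)\log2$. Indeed, if $u$ or $w$ is at least $\pi$, subtract $\pi$ from it and apply (\ref{ideal}). Otherwise the left side is non-positive, by (\ref{ideal}) for $\pi-u$ and $\pi-w$. Adding the bounds (\ref{ideal}) for the other three pairs gives $\Psi\leqslant\pi\log2$.

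For a matching with all $s_{ij}\leqslant\pi$, we have $\Psi\leqslant\sum\omega(s_{ij})$, where $\omega(s)=2\Lambda(s/2)-2\Lambda(s)$. As $\omega''=\frac12\cot\frac s2-\tan\frac s2$, the function $\omega$ is convex on $[0,s_0]$ and concave on $[s_0,\pi]$ for some $s_0<\pi/2$. At $\pi/2$ and $2\pi/3$ its values are $2\Lambda(\pi/4)=0.91596\ldots$ and $4\Lambda(\pi/3)=1.35325\ldots$, and its slopes are $\frac32\log2$ and $\frac12\log3$. The two tangent lines give
$$\omega(s)\leqslant\min\{1.04s-0.717,\ 0.55s+0.203\}\leqslant0.66s\quad\text{on }[s_0,\pi].$$
Since $\omega(0)=0$, convexity gives $\omega(s)\leqslant0.66s$ on $[0,s_0]$ too. Thus $\Psi\leqslant1.32\pi$.

At least one matching is of the first kind, so $\Phi\leqslant\frac\pi4(\log2+3.96)<3.655<v_8$.
\end{proof}

To the $k$-th term of (\ref{F}) we attach the number $t=hk-7(\pi-h)/4$. Then
$$h\big(k-T_i+\tfrac12\big)=u_i+\tfrac h4,\qquad h\big(Q_j-k+\tfrac12\big)=w_j+\tfrac h4,\qquad h\big(Q_j-T_i+\tfrac12\big)=u_i+w_j,$$
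and $(x,t)\in\Omega$. By Lemma \ref{fact} (1) and the uniform continuity of $\Lambda$, this term, with its prefactor, has modulus $e^{(\Phi(x,t)+o(1))/h}$, uniformly. Lemma \ref{max} and Lemma \ref{fact} (2) now give the following.

\begin{lemma}\label{terms}
For every $\delta>0$ there is $\gamma>0$ such that the terms of (\ref{F}) with $|(x,t)|_\infty\geqslant\delta$ are $O(e^{(v_8-\gamma)/h})$. For $x\in X_0^6$ and $(x,t)$ in a fixed neighborhood of the origin, the term equals $\frac{h^2}\pi g_h(x,t)e^{\Phi(x,t)/h}$. Here $g_h$ is holomorphic on a fixed complex neighborhood, on which uniformly
$$g_h=\prod_{i=1}^4(2\sin u_i)^{-1/4}\prod_{j=1}^4(2\sin w_j)^{-1/4}+O(h).$$
\end{lemma}

\section{Computation of the relative Turaev-Viro invariants}

Define the Fourier transform
$$\widehat F(p)=\sum_{x\in X^6}\mathsf F(x)\,e^{\ii\,p\cdot x/h},\qquad p\in\mathbb R^6.$$
It changes sign when $2\pi$ is added to one coordinate. For $p=(p_s)_{s\in T}\in\mathbb R^{6|T|}$, let $Lp\in\mathbb R^E$ have as its $e$-th entry the sum of the coordinates of $p$ at the corners at $e$. For $y\in\mathbb R^E$ put
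$$\mathcal A(y)=\{p\in(-\pi,\pi]^{6|T|}\mid Lp=y\},\qquad Z(y)=\int_{\mathcal A(y)}\prod_{s\in T}\widehat F(p_s)\,dp.$$
Here $dp$ is Lebesgue measure in the coordinates that remain after one corner at each edge is omitted. One should think of $2p$ as the dihedral angles and $2y$ as the cone angles.

\begin{proposition}\label{computation}
Let $y_e=|h(b_e+1)-\pi|\in(0,\pi)$. Then
$$\TV_r(M,E,\mathbf b)=\frac{\epsilon_r^\chi\,2^{\beta_2}\,(2\pi)^{|E|-6|T|}}{(2\sin h)^{|E|}}\sum_{m\in\mathbb Z^E}(-1)^{\sum m_e}Z(y-2\pi m).$$
Only a bounded number of the sets $\mathcal A(y-2\pi m)$ are non-empty.
\end{proposition}

\begin{proof}
Each face of $\mathcal T$ occurs twice, so the signs in Lemma \ref{sym} (1) cancel. By (\ref{H}),
$$\TV_r(M,E,\mathbf b)=\frac{\epsilon_r^{|E|+|T|}}{(\sin h)^{|E|}}\sum_{x\in X^E}\prod_e\cos\frac{x_ey_e}h\prod_sF(x_s).$$
The odd edges of an admissible coloring form a $\mathbb Z_2$-cocycle of $(M,\partial M)$, and there are $2^{\beta_2}$ such cocycles. On each tetrahedron a cocycle is a sum of triples of edges at a vertex. By Lemma \ref{sym} (2), changing the signs of $x$ along a cocycle does not change the summand. The last sum is therefore $2^{\beta_2}$ times the sum over $X_0^E$ (compare \cite[Theorem 2.9]{DKY}). As $\mathsf F$ is even, it equals
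\begin{equation}\label{full}
2^{\beta_2-|E|}\sum_{x\in X^E}e^{\ii\,y\cdot x/h}\prod_s\mathsf F(x_s).
\end{equation}

Give each corner its own variable in $X$. If $x_1,\dots,x_d$ are the variables at an edge $e$, then the numbers $(x_j-x_d)/h$ are integers. With $p_d'=y_e-p_1-\dots-p_{d-1}$, it follows that
$$\frac1{(2\pi)^{d-1}}\int_{(-\pi,\pi]^{d-1}}e^{\ii(p_1x_1+\dots+p_{d-1}x_{d-1}+p_d'x_d)/h}\,dp_1\cdots dp_{d-1}$$
equals $e^{\ii\,y_ex_d/h}$ if $x_1=\dots=x_d$, and $0$ otherwise. Insert this in (\ref{full}) at each edge and sum over all corner variables. Finally write $p_d'=p_d+2\pi m_e$ with $p_d\in(-\pi,\pi]$, which produces the sign $(-1)^{m_e}$.
\end{proof}

\section{The Fourier transform of the quantum $6j$-symbol}

Nothing in this section depends on $(M,\mathcal T)$.

\subsection{A saddle point approximation for lattice sums}

\begin{lemma}\label{saddle}
Let $\Gamma\subset\mathbb R^n$ be a lattice with dual $\Gamma^\vee$, and let $\Gamma_h$ be a translate of $h\Gamma$. Let $S(\xi,z)$ and $g_h(\xi,z)$ be holomorphic on a fixed neighborhood of the origin of $\mathbb C^n\times\mathbb C^k$, with $g_h=g+O(h)$ uniformly and $g(0,0)\ne0$. Suppose $S_0=S(\cdot,0)$ is real on $\mathbb R^n$ and has a non-degenerate maximum at $0$. Fix a sufficiently small $\delta>0$, and let the sums below run over $\xi\in\Gamma_h$ with $|\xi|_\infty<\delta$.
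\begin{enumerate}[(1)]
\item Let $\xi_z$ be the critical point of $S(\cdot,z)$ near $0$. Uniformly for $z$ in a neighborhood of $0$ independent of $h$,
$$\sum_\xi g_h(\xi,z)e^{S(\xi,z)/h}=\frac{(2\pi/h)^{n/2}}{\operatorname{covol}\Gamma}\,\frac{g(\xi_z,z)\,e^{S(\xi_z,z)/h}}{\sqrt{\det(-\partial_\xi^2S(\xi_z,z))}}\,(1+O(h)).$$
\item If $K\subset\mathbb R^n$ is compact and disjoint from $2\pi\Gamma^\vee$, there is $\gamma>0$ such that, uniformly for $p\in K$,
$$\sum_\xi g_h(\xi,0)e^{(S_0(\xi)+\ii\,p\cdot\xi)/h}=O\big(e^{(S_0(0)-\gamma)/h}\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta$ so small that on the cube $|\xi|_\infty\leqslant\delta$ the Hessian of $S_0$ is negative definite. Then $S_0(\xi)\leqslant S_0(0)-a|\xi|^2$ there, for some $a>0$. Choose smooth functions $\psi,\beta:\mathbb R^n\to[0,1]$, where $\psi$ is supported in $|\xi|_\infty<\delta$ and is $1$ on $|\xi|_\infty\leqslant\delta/2$, and $\beta$ is supported in $|\xi|_\infty<\delta/2$ and is $1$ on $|\xi|_\infty\leqslant\delta/4$.

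For small $z$, inserting $\psi$ changes the sums by $O(e^{(S_0(0)-\gamma)/h})$ for some $\gamma>0$. By Poisson summation, each sum then becomes
$$\frac1{h^n\operatorname{covol}\Gamma}\sum_{\nu\in2\pi\Gamma^\vee}c_\nu\int\psi g_h\,e^{(S+\ii\,\zeta\cdot\xi)/h}\,d\xi,\qquad|c_\nu|=1,\quad c_0=1,$$
with $\zeta=\nu$ in (1), and with $\zeta=p+\nu$ and $z=0$ in (2). Except for $\nu=0$ in (1), we have $|\zeta|\geqslant\zeta_0$ for a fixed $\zeta_0>0$.

For such a $\zeta$, integrate by parts $n+1$ times in the direction of $\zeta$. This gives a factor $|\zeta|^{-n-1}$, and replaces $\psi g_h$ by a uniformly bounded amplitude that is holomorphic where $|\operatorname{Re}\xi|_\infty<\delta/2$. Now move $\xi$ to $\xi+\ii\,\tau\beta(\xi)\zeta/|\zeta|$ with $\tau>0$ small. Since $S_0$ is real on $\mathbb R^n$, we have $\operatorname{Re}S_0(\xi+\ii v)\leqslant S_0(\xi)+C|v|^2$. Hence for $z=0$ and $\tau\leqslant\zeta_0/(2C)$, the real part of $S+\ii\,\zeta\cdot\xi$ on the new contour is at most
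$$S_0(0)-a|\xi|^2-\tfrac12\tau\zeta_0\beta(\xi).$$
This is below $S_0(0)$ by a fixed amount, and the gap persists for small $z$. Summing over $\nu$ proves (2), and shows that only $\nu=0$ matters in (1).

For $\nu=0$, move $\xi$ to $\xi+\ii\,\beta(\xi)\operatorname{Im}\xi_z$. For small $z$, on the part $|\xi|_\infty\leqslant\delta/4$ the function $\operatorname{Re}S$ is strictly concave with its maximum at $\xi_z$. On the rest of the contour it is smaller by a fixed amount. The usual saddle point approximation gives (1).
\end{proof}

Apply Lemma \ref{saddle} (1) to the sum over $t$ in (\ref{F}), with parameter $z=x$. By Lemma \ref{terms} and (\ref{Taylor}), for $x\in X_0^6$ near $0$,
\begin{equation}\label{CM}
F(x)=h^{3/2}A(x)\,e^{V(x)/h}(1+O(h)),
\end{equation}
where $A$ is holomorphic near $0$ and $A(0)>0$. Chen and Murakami \cite{CM} evaluated this coefficient:
\begin{equation}\label{A}
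A(x)=(4\pi)^{-1/2}\big(-\det\Gram(x)\big)^{-1/4}.
\end{equation}
Here $\Gram(x)$ is the Gram matrix, with off-diagonal entries $-\cos x_i$, of the tetrahedron in Theorem \ref{vol}. We use (\ref{A}) only to write the constant in Theorem \ref{asymp} in closed form.

\subsection{Holomorphic interpolation}

The function $\mathsf F$ is defined by a different formula on each of the $64$ reflected copies of $X_0^6$. We show that near the origin it is nevertheless the restriction of a single holomorphic function with controlled asymptotics.

\begin{proposition}\label{interp}
There are a polydisc $P$ about $0\in\mathbb C^6$ and, for small $h$, holomorphic functions $J_h$ on $P$ such that $J_h=\mathsf F$ on $X^6\cap P$ and, uniformly on $P$,
$$J_h(z)=h^{3/2}A(z)\,e^{V(z)/h}(1+O(h)).$$
Moreover, for $p$ near $0$, the critical value of $x\mapsto V(x)+\ii\,p\cdot x$ near $x=0$ is $W(p)$.
\end{proposition}

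\begin{proof}
Expand $\sum_{x\in X_0^6}F(x)^2e^{\ii\,x\cdot z^*/h}$ as a sum over $(x,t,t')$, which lies in a translate of $h(2\mathbb Z^6\times\mathbb Z^2)$. By Lemma \ref{terms}, the terms outside a small cube contribute $O(e^{(2v_8-\gamma+6\pi|z|_\infty)/h})$ for some $\gamma>0$. To the other terms apply Lemma \ref{saddle} (1) with
$$S=\Phi(x,t)+\Phi(x,t')+\ii\,x\cdot z^*.$$
For $z$ near $0$ we find that the whole sum is $B(z)e^{V_1(z)/h}(1+O(h))$. Here $B$ is holomorphic with $B(0)>0$, and $V_1(z)$ is the critical value of $2V(x)+\ii\,x\cdot z^*$, with $V_1(0)=2v_8$.

Since $V$ is even, so is $V_1$. Averaging over the $64$ sign changes of $z$ turns the exponential into the product of cosines in (\ref{G}). So on a small polydisc $P$,
$$G_h(z)=h^3B_1(z)\,e^{V_1(z)/h}(1+O(h)),$$
with $B_1$ holomorphic and bounded away from $0$, and $B_1(0)>0$. Thus $G_h$ has no zeros in $P$ for small $h$. It is real on $\mathbb R^6$, because $F^2$ is real, so it is positive on $P\cap\mathbb R^6$. Let $J_h$ be its holomorphic square root that is positive there.

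If $P$ is small, all factorials in (\ref{F}) are positive for $x\in X_0^6\cap P$, so $\mathsf F>0$ on $X^6\cap P$. As $G_h=\mathsf F^2$ on $X^6$, we obtain $J_h=\mathsf F$ on $X^6\cap P$.

The sets $X_0^6\cap P$ become dense in $P\cap\mathbb R^6$ as $h\to0$. Comparison with (\ref{CM}) therefore gives first $V_1=2V$ and then $B_1=A^2$ on $P\cap\mathbb R^6$, and hence on $P$. Setting $z^*=2p$ in $V_1=2V$ gives the last assertion.
\end{proof}

\subsection{Asymptotics of the Fourier transform}

\begin{proposition}\label{FT}
There are $\rho\in(0,\pi)$ and $\gamma>0$ such that the Hessian $W''$ is negative definite on $\mathcal B=[-\rho,\rho]^6$ and the following estimates hold uniformly.
\begin{enumerate}[(1)]
\item For $p\in\mathcal B$, with $l=-\nabla W(p)$,
$$\widehat F(p)=(2\pi)^3h^{-3/2}A(\ii\,l)\sqrt{\det(-W''(p))}\ e^{W(p)/h}(1+O(h)),\qquad A(\ii\,l)>0.$$
\item For $p\in[-\pi,\pi]^6\smallsetminus\mathcal B$, $\ \widehat F(p)=O(e^{(v_8-\gamma)/h})$.
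\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{terms}, the points $x$ outside a small cube contribute $O(e^{(v_8-\gamma')/h})$ to $\widehat F(p)$, for some $\gamma'>0$ and all real $p$. Inside the cube replace $\mathsf F$ by $J_h$, and apply Lemma \ref{saddle} with
$$\Gamma=\mathbb Z^6,\qquad S=V(x)+\ii\,p\cdot x,\qquad g_h=h^{-3/2}J_he^{-V/h}.$$
By Proposition \ref{interp}, the critical value is $W(p)$. Differentiating in $p$ shows that the critical point $x_p$ satisfies $\nabla W(p)=\ii\,x_p$ and $W''(p)=V''(x_p)^{-1}$. In particular $x_p=\ii\,l$. Lemma \ref{saddle} (1) and (\ref{W}) now give (1) for small $\rho$. The compact set $[-\pi,\pi]^6\smallsetminus(-\rho,\rho)^6$ misses $2\pi\mathbb Z^6$, so Lemma \ref{saddle} (2) gives (2).
\end{proof}

\section{Asymptotics}\label{Asy}

We first fix the constant $c$. By (\ref{W}), the map $p\mapsto-\nabla W(p)$ has an analytic inverse $l\mapsto p(l)$ near $0$, which commutes with sign changes of the coordinates. Hence $p_i(l)/l_i$ is analytic, and its value at $0$ is $1/2$. With $\rho$ and $\gamma$ from Proposition \ref{FT}, choose $\lambda>0$ so that
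\begin{equation}\label{lambda}
6\pi\lambda\leqslant\frac\gamma2,\qquad\text{and for }|l|_\infty\leqslant\lambda,\qquad p(l)\in\operatorname{int}\mathcal B,\qquad\frac{p_i(l)}{l_i}\geqslant\frac14.
\end{equation}
We set $c=\lambda/4$. None of these choices involves $(M,\mathcal T)$.

For $|l|_\infty\leqslant\lambda$, put
$$C(l)=\max_{p\in\mathcal B}\big(W(p)+l\cdot p\big).$$
For $l\geqslant0$ this is the co-volume of \cite{LY}. By strict concavity, the maximum is attained only at $p(l)$. So $\nabla C=p(l)$, the Hessian $C''=(-W'')^{-1}$ is positive definite, and $C\geqslant W(0)=v_8$.

\subsection{Critical points and critical values}

Let $\mathcal Y=\{y\in\mathbb R^E\mid|y_e|<\lambda d_e/4\text{ for all }e\}$. If $\theta_e\leqslant c\,d_e$ for all $e$, then $\bth/2\in\mathcal Y$. For $l\in\mathbb R^E$, write $l_s\in\mathbb R^6$ for its values on the edges of $s$.

\begin{proposition}\label{crit}
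For $y\in\mathcal Y$, the function $l\mapsto\sum_sC(l_s)-y\cdot l$ on $[-\lambda,\lambda]^E$ has a unique minimum point $l(y)$, which is interior. Let $\mathcal V(y)$ be the minimum value and let $\bar p(y)=(p(l_s(y)))_{s\in T}$.
\begin{enumerate}[(1)]
\item The functions $l$ and $\mathcal V$ are analytic, $\mathcal V$ is even, $\nabla\mathcal V=-l$, and $l_e(y)$ has the sign of $y_e$.
\item The point $\bar p(y)$ is the unique maximum point of $\sum_sW(p_s)$ on $\mathcal A(y)\cap\mathcal B^T$, and the maximum value is $\mathcal V(y)$.
\item If all $y_e\geqslant0$, then $M_{E_{2y}}$ exists, its edge lengths are $l(y)$, and its volume is $\mathcal V(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Hessian of the function is $L\big(\bigoplus_sC''(l_s)\big)L^{\mathsf T}$, which is positive definite. Its derivative in $l_e$ is $\sum p_i(l_s)-y_e$, where the sum is over the $d_e$ corners at $e$. By (\ref{lambda}), this derivative is positive when $l_e=\lambda$ and negative when $l_e=-\lambda$. So the minimum point is unique and interior, and $L\bar p(y)=y$.

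In particular, $y_e$ is a positive multiple of $l_e(y)$. The rest of (1) follows from the implicit function theorem and the evenness of $C$.

For $p\in\mathcal A(y)\cap\mathcal B^T$ and $l=l(y)$,
$$\sum_sW(p_s)=\sum_s\big(W(p_s)+l_s\cdot p_s\big)-l\cdot y\leqslant\mathcal V(y),$$
with equality exactly at $\bar p(y)$. This proves (2).

If $y\geqslant0$, then $\bar p(y)\geqslant0$, and the tetrahedron with dihedral angles $2\bar p_s(y)$ has edge lengths $l_s(y)$. A right-angled hexagon is determined by three alternate sides, so these tetrahedra glue by isometries. The cone angles are $2L\bar p(y)=2y$, which proves (3).
\end{proof}

From now on $\bth$ and $\mathbf b^{(r)}$ are as in Theorem \ref{asymp}. We write $y^\infty=\bth/2$ and $y=\bth^{(r)}/2$. Then $y\to y^\infty$, and $y\in\mathcal Y\cap(0,\pi)^E$ for large $r$. Implied constants may now depend on $\mathcal T$ and $\bth$. Write $Z=Z_0+Z_1$, where $Z_0$ is the integral over the set on which every $p_s$ lies in $\mathcal B$.

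\subsection{Estimate of the non-leading terms}

Define $U=W$ on $\mathcal B$ and $U=v_8-\gamma$ on $[-\pi,\pi]^6\smallsetminus\mathcal B$. By Proposition \ref{FT}, $\widehat F=O(h^{-3/2}e^{U/h})$ on $[-\pi,\pi]^6$. For $p\in\mathbb R^6$, let $p^+=(|p_1|,\dots,|p_6|)$. The next lemma is the step that makes the hypothesis of Theorem \ref{main} local.

\begin{lemma}\label{key}
Let $\tilde y\in\mathcal Y\cap[0,\pi]^E$, $m\in\mathbb Z^E$ and $p\in\mathcal A(\tilde y-2\pi m)$. Let $n$ be the number of tetrahedra $s$ with $p_s\notin\mathcal B$. Then
$$\sum_sU(p_s)\leqslant\mathcal V(\tilde y)-\frac{n\gamma}2.$$
If $n=0$ and equality holds, then $|\tilde y_e-2\pi m_e|=\tilde y_e$ for all $e$.
\end{lemma}

\begin{proof}
Let $l=l(\tilde y)\in[0,\lambda]^E$. Since $0\leqslant\tilde y_e\leqslant\pi$,
\begin{equation}\label{triangle}
\sum_{\text{corners at }e}|p_{s,i}|\geqslant|\tilde y_e-2\pi m_e|\geqslant\tilde y_e.
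\end{equation}
Multiplying by $l_e$ and summing over the edges gives
$$\sum_sU(p_s)\leqslant\sum_s\big(U(p_s)+l_s\cdot p_s^+\big)-l\cdot\tilde y.$$
If $p_s\in\mathcal B$, then $U(p_s)=W(p_s^+)$. So the $s$-th summand is at most $C(l_s)$, with equality only if $p_s^+=p(l_s)$. If $p_s\notin\mathcal B$, then by (\ref{lambda}) the summand is at most
$$v_8-\gamma+6\pi\lambda\leqslant C(l_s)-\frac\gamma2.$$
As $\sum_sC(l_s)-l\cdot\tilde y=\mathcal V(\tilde y)$, the inequality follows.

If $n=0$ and equality holds, then $p_s^+=\bar p_s(\tilde y)$ for all $s$. The left side of (\ref{triangle}) is then $\tilde y_e$, which proves the last claim.
\end{proof}

Let $\mathcal M$ be the set of $m\in\mathbb Z^E$ with $|y^\infty_e-2\pi m_e|=y^\infty_e$ for all $e$. Explicitly, $m_e=0$ if $\theta_e<2\pi$, and $m_e\in\{0,1\}$ if $\theta_e=2\pi$.

\begin{proposition}\label{other}
There is $\gamma'>0$ such that $Z_1(y-2\pi m)$ for all $m$, and $Z_0(y-2\pi m)$ for $m\notin\mathcal M$, are $O(e^{(\mathcal V(y)-\gamma')/h})$.
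\end{proposition}

\begin{proof}
For $Z_1$, apply Lemma \ref{key} with $\tilde y=y$ and $n\geqslant1$.

For $Z_0$, fix one of the finitely many relevant $m\notin\mathcal M$. Suppose that along a subsequence there are points of $\mathcal A(y-2\pi m)\cap\mathcal B^T$ at which $\sum_sW(p_s)\geqslant\mathcal V(y)-o(1)$. By compactness, they have a limit point in $\mathcal A(y^\infty-2\pi m)\cap\mathcal B^T$ at which $\sum_sW(p_s)\geqslant\mathcal V(y^\infty)$. The equality case of Lemma \ref{key} gives $m\in\mathcal M$, a contradiction. So for large $r$ the exponent stays below $\mathcal V(y)$ by a fixed amount.
\end{proof}

\subsection{Asymptotics of the leading terms}

On $\mathcal Y$ define
$$K(y)=\det\Big(\frac{\partial y_e}{\partial l_{e'}}\Big)^{-1/2}\prod_sA\big(\ii\,l_s(y)\big).$$
The matrix $(\partial y_e/\partial l_{e'})$ is the positive definite Hessian in the proof of Proposition \ref{crit}. So $K$ is smooth, positive and even.

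\begin{proposition}\label{leading}
We have
\begin{multline*}
\sum_{m\in\mathcal M}(-1)^{\sum m_e}Z_0(y-2\pi m)\\
=(2\pi)^{6|T|-\frac{|E|}2}h^{\frac{3|T|-|E|}2}K(y)\prod_{e:\,\theta_e=2\pi}\big(1-e^{-2k_el_e(y)}\big)\,e^{\mathcal V(y)/h}(1+O(h)).
\end{multline*}
\end{proposition}

\begin{proof}
For $m\in\mathcal M$, the points $y'=y-2\pi m$ converge to a point of $\mathcal Y$. By Proposition \ref{crit} (2), the exponent $\sum_sW(p_s)$ in $Z_0(y')$ has a unique maximum at $\bar p(y')$, which is interior and non-degenerate. By Proposition \ref{FT} (1), the amplitude is positive and smooth up to a factor $1+O(h)$. Laplace's method therefore applies, uniformly in $y'$.

Let $R=\bigoplus_s(-W''(\bar p_s(y')))$. The Gaussian integral that occurs is
$$\int_{\ker L}e^{-p\cdot Rp/(2h)}\,dp=(2\pi h)^{\frac{6|T|-|E|}2}(\det R)^{-1/2}\det(LR^{-1}L^{\mathsf T})^{-1/2}.$$
The factor $(\det R)^{-1/2}$ cancels the determinants in Proposition \ref{FT} (1), and $LR^{-1}L^{\mathsf T}=(\partial y_e/\partial l_{e'})$. Hence
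\begin{equation}\label{Laplace}
Z_0(y')=(2\pi)^{6|T|-\frac{|E|}2}h^{\frac{3|T|-|E|}2}K(y')\,e^{\mathcal V(y')/h}(1+O(h)).
\end{equation}

It remains to check that the terms do not cancel. Since $\pi-y_e=hk_e$, we have $|y'_e|=y_e+2hm_ek_e$. Put $k=\sum_em_ek_e$, so that $hk\to0$. As $K$ and $\mathcal V$ are even and $\nabla\mathcal V=-l$,
$$\frac{K(y')e^{\mathcal V(y')/h}}{K(y)e^{\mathcal V(y)/h}}=\exp\Big(-2\sum_em_ek_el_e(y)+O(hk^2)\Big).$$
On the edges with $\theta_e=2\pi$, the lengths $l_e(y)$ are bounded below by some $l_0>0$. The right side is therefore $\exp(-2\sum_em_ek_el_e(y))+O(hk^2e^{-l_0k})$, and this error is $O(h)$.

Summing over $m\in\mathcal M$ with signs gives the stated product, plus $O(h)$. Since $k_e\geqslant1$, each factor of the product is at least $1-e^{-2l_0}$. So the error is also $O(h)$ in relative terms.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{asymp}]
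By Propositions \ref{computation}, \ref{other} and \ref{leading},
$$\TV_r(M,E,\mathbf b^{(r)})=\epsilon_r^\chi\,2^{\beta_2-|E|}(2\pi)^{\frac{|E|}2}h^{-\frac{3\chi}2}K(y)\prod_{e:\,\theta_e=2\pi}\big(1-e^{-2k_el_e(y)}\big)\,e^{\mathcal V(y)/h}(1+O(h)).$$
By Proposition \ref{crit} (3), $\mathcal V(y)=\Vol(M_{E_{\bth^{(r)}}})$ and $l_e(y)=l^{(r)}_e$. We have $\Gram(\ii\,l_s)=\Gram_s$ and $\bth^{(r)}=2y$, so (\ref{A}) gives
$$K(y)=2^{\frac{|E|}2}(4\pi)^{-\frac{|T|}2}\,2^{\frac{3|T|-|E|}2}\,\mathbb T(\bth^{(r)})^{-1/2}.$$
Substituting this and $h=2\pi/r$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The metric exists by Proposition \ref{crit} (3). In Theorem \ref{asymp}, the modulus of the factor in front of the exponential lies between two fixed powers of $r$. Finally, $\mathcal V(y)\to\mathcal V(y^\infty)=\Vol(M_{E_\bth})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
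Let $N\geqslant2\pi/c$. If all $d_e\geqslant N$, then every $\bth\in[0,2\pi]^E$ satisfies the hypothesis of Theorem \ref{main}. Taking $\mathbf b^{(r)}=\mathbf 0$ gives the statement about $\TV_r(M)$. The lift of $\mathcal T$ to a finite cover is an ideal triangulation in which each edge has the valence of its image, so the same argument applies to the cover.
\end{proof}

\end{document}
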